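\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bS}{\mathbb S}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\half}{\tfrac12}
\newcommand{\Of}{\Omega^{\mathrm{fib}}}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}
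\title[Cobordism and scissors congruence of manifold bundles]{Cobordism and scissors congruence of manifold bundles over a finite complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify smooth bundles of closed oriented manifolds over an arbitrary finite complex up to fiberwise cobordism, after inverting $2$ and the product with a closed manifold of positive dimension. The complete invariants are the Pontryagin--Thom class and the Witt class of the monodromy, and the family signature theorem is the only relation between them. Over surfaces of positive genus, in high fiber dimensions, no products are needed. After inverting a single $4$-manifold, we identify the parametrized cut-and-paste group with a Witt group, and we compute all homotopy groups of the parametrized cobordism category away from $2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
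\tableofcontents

\section{Introduction}

A closed oriented manifold is determined up to cobordism by its characteristic numbers, and its cut-and-paste class is determined by its Euler characteristic and signature \cite{KKNO}. Both relations make sense for smooth bundles over a fixed base $B$, but the classical proofs break down. A cobordism of total spaces need not fiber over $B$, and a bundle need not have a fiberwise handle decomposition. Already for $B=S^1$ the first relation is bordism of diffeomorphisms, where Kreck \cite{Kreck} found infinitely many new invariants.

Raptis and Steimle \cite{RS} organized the bundles over $B$ into a parametrized cobordism category. Its homotopy type is known when $B$ is a point \cite{GMTW}, and they left the general case open. Merling, Raptis and Semikina \cite{MRS} mapped this category to a parametrized scissors congruence $K$-theory, and identified $K_0$ of the latter with a cut-and-paste group of bundles. That group is given by generators and relations. In this paper we give a stable computation of these groups, away from $2$, for every finite base.

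Throughout, $B$ is a connected finite complex, and manifolds and fibers of bundles are smooth, compact and oriented. Let $\Of_d(B)$ be the group of bundles $E\to B$ with closed $d$-dimensional fibers, modulo fiberwise boundaries. There are two basic invariants. One is the Pontryagin--Thom class $\alpha(E)\in MSO^{-d}(B)$. Rationally it records the Miller--Morita--Mumford classes of all monomials in the Pontryagin classes. The other is the class $w(E)$ of the intersection form of the fiber, with its monodromy, in a Witt group $W_d(B)$ of representations of $\pi_1B$. Both invariants have a signature in $L^{-d}(B)$, where $L\simeq KO[\half]$, and the family signature theorem says that the two signatures agree (see Section~\ref{sec:sign}). So there is a map of modules over the oriented cobordism ring
\[
\Phi=(\alpha,w)\colon \Of_d(B)[\half]\longrightarrow \cA_d(B):=MSO^{-d}(B)[\half]\times_{L^{-d}(B)}W_d(B)[\half].
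\]

\begin{thm}\label{main}
For every connected finite complex $B$ and every closed manifold $N$ of positive dimension, $\Phi$ induces an isomorphism
\[
\Of_*(B)[\half,N^{-1}]\cong\cA_*(B)[N^{-1}].
\]
\end{thm}

Thus, if $\alpha(E)$ and $w(E)$ vanish, then $2^a$ copies of $E\times(\CP^2)^r$ bound a bundle over $B$ for some $a$ and $r$. In the same stable sense, every pair of invariants allowed by the family signature theorem occurs.

Without the factors of $N$ the statement is false. For $G=(\Z/2)^2$, the $G$-sets $G\sqcup *\sqcup *$ and $\bigsqcup_{|H|=2}G/H$ define two six-fold coverings of the torus. Their forms are positive definite on isomorphic sums of characters, so they have the same image under $\Phi$. No multiples of them are cobordant, since a cobordism would give an isomorphism of coverings. Over surfaces this happens only in low dimensions.

\begin{thm}\label{surfaces}
There is a $d_0$ such that $\Phi\colon\Of_d(B)[\half]\to\cA_d(B)$ is an isomorphism for all $d\ge d_0$ and all closed oriented surfaces $B$ of positive genus.
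\end{thm}

Let $SK_d(B)$ be the cut-and-paste group of bundles over $B$ with closed $d$-dimensional fibers, and let $\cC_d(B)$ be the oriented parametrized cobordism category. Put
\[
\Pi=\CP^2\#\CP^2\#(S^1\times S^3)\#(S^1\times S^3).
\]
This manifold has Euler characteristic $0$ and signature $2$.

\begin{thm}\label{SK}
For every connected finite complex $B$, the Witt class induces an isomorphism $SK_*(B)[\Pi^{-1}]\cong W_*(B)[\half]$.
\end{thm}

\begin{thm}\label{cobcat}
For every connected finite complex $B$ and all $k\ge0$,
\[
\colim_r\pi_k|\cC_{d+4r}(B)|[\half]\cong\colim_r\cA_{d+k-1+4r}(B),
\]
where both colimits are taken along multiplication by $\Pi$.
\end{thm}

Corollary~\ref{K0} translates Theorem~\ref{SK} to the group $K_0^\square$ of \cite{MRS}. We do not treat the prime $2$, the kernel of $\Phi$ before stabilization over a general base, or the invariants of Euler characteristic type, which are lost on inverting $\Pi$.

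To prove Theorem~\ref{main} we take $B$ to be a manifold, choose a null-bordism $Z\to B$ of the total space, and alter $Z$ until its homotopy fiber is finite. In general this is a nonlinear problem. After crossing with a manifold of large dimension, however, the failure of finiteness can be confined to a range of degrees of bounded length around the middle. There the problem is metastable, and it is governed by a quadratic form on a parametrized spectrum over $B\times BSO$. The main algebraic result is that, away from $2$, the Witt class is the only obstruction to killing this form, and that it can be killed within a range whose length is still bounded.

\subsection{Related work}
For $B=S^1$, Kreck's theorem is integral and needs no stabilization when $d\ge4$; see also Quinn \cite{Q79}. Since the circle is a retract of the torus, Theorem~\ref{surfaces} contains its high-dimensional part away from $2$. Cobordism categories of bundles also appear in \cite[\S5.2]{Ayala}. The family signature theorem goes back to Atiyah and Meyer; for the form used here see \cite{LR,RW}. Realization of characteristic numbers is studied in \cite{GRW} with the base allowed to vary, and in \cite{Frenck} over spheres.

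Several tools are borrowed. Obtaining quadratic structures from a Hopf invariant is Ranicki's idea \cite{R80,CR}, and we use it for parametrized spectra, in the setting of \cite{Lurie,CDH}. The square root in Lemma~\ref{rational} adapts Karoubi's proof of homotopy invariance of Witt groups \cite{Karoubi}. Section~\ref{sec:bundles} relies on the fibering theory of Casson and Quinn \cite{Casson,Q70,BLR} and on the product formula for concordances \cite{Hatcher,BL}.

\subsection{Outline}
Section~\ref{sec:rec} contains recollections, and Section~\ref{sec:alg} the algebraic result. In Section~\ref{sec:real} we realize algebraic null-cobordisms by Poincar\'e pairs. In Section~\ref{sec:fib} we make homotopy fibers finite, and in Section~\ref{sec:bundles} we pass to smooth bundles and prove Theorems~\ref{main} and~\ref{surfaces}. Theorems~\ref{SK} and~\ref{cobcat} are deduced in Section~\ref{sec:SK}.

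\section{Recollections on signatures and parametrized duality}\label{sec:rec}

\subsection{The family signature}\label{sec:sign}
Put $\pi=\pi_1B$. The finite-dimensional $\Q\pi$-modules that contain an invariant lattice are closed under subquotients and duals. They are also closed under extensions, as one sees by clearing denominators in the matrices of finitely many generators. Let $W_{2k}(B)$ be the Grothendieck group of such modules with a nondegenerate invariant $(-1)^k$-symmetric form, modulo those with an invariant Lagrangian. Put $W_d(B)=0$ for odd $d$. The middle rational homology of the fiber defines $w(E)$, and also $w(P)$ for a fibration $P\to B$ with oriented Poincar\'e fiber. Crossing with a closed manifold multiplies $w$ by its signature.

Let $L$ be the symmetric $L$-theory spectrum of $\mathbb R$ with $2$ inverted, so that $\pi_*L=\Z[\half,t^{\pm1}]$ with $|t|=4$, and $L^q(\Z)[\half]\simeq L$. Let $\sigma\colon MSO\to L$ be the Sullivan--Ranicki orientation. A local system of forms is a family of Poincar\'e complexes, which gives $\sign\colon W_d(B)\to L^{-d}(B)$. These two maps define $\cA_d(B)$, and the family signature theorem states that $\sigma\alpha(E)=\sign w(E)$ \cite{RW}.

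By a theorem of Sullivan (see \cite[\S3.1]{RW}), $L^*(B)\cong MSO^*(B)\otimes_{MSO^*}\Z[\half,t^{\pm1}]$. Since $t=\sigma(\CP^2)$ and $B$ is finite,
\begin{equation}\label{onto}
\sigma\colon MSO^{-d}(B)[\half]\to L^{-d}(B)\quad\text{is onto for all large $d$.}
\end{equation}
For a closed oriented surface, which is stably a wedge of spheres, this holds for all $d\ge0$.

Both sides of $\Phi$ are contravariant in $B$. Every finite complex is a retract of the double of a regular neighborhood in Euclidean space. So until the end of Section~\ref{sec:bundles} we assume that \emph{$B$ is a closed stably parallelizable manifold of dimension $b\ge1$}. Then $MSO^{-d}(B)$ is the bordism group $\Omega_{b+d}(B)$, and $\alpha(E)$ is the class of $E\to B$. We write $X=BSO$, with finite skeleta $X^{(j)}$, and $Y=B\times X$.

\subsection{Quadratic complexes}
Let $S$ be a connected space with an oriented stable vector bundle $\nu$ of rank $0$; on $Y$ we use the universal one. A local system of spectra on $S$ is \emph{finite} if it is built from finitely many cells. For a space $U$ over $S$, let $\bS[U]$ be its fiberwise suspension spectrum, and put $\bS[U,U']=\cofib(\bS[U']\to\bS[U])$. Set
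\[
\langle C\rangle=\colim_S(C\otimes\bS^\nu),\qquad \beta(C,C')=\langle C\otimes C'\rangle,\qquad Q(C)=\beta(C,C)_{hC_2}.
\]
Fix an integer $m$. The dual of a finite $C$ is defined by $\map(C^*,-)=\Sigma^{-m}\beta(C,-)$; the dual of a $k$-cell is an $(m-k)$-cell. A closed $m$-manifold $V$ with a normal map to $(S,\nu)$ has a class $[V]\in\pi_m\langle\bS[V]\rangle$, whose diagonal $\Delta[V]$ gives an equivalence $\bS[V]^*\simeq\bS[V]$. Similarly, for a cobordism $U$, the objects $\bS[U,\partial_0U]$ and $\bS[U,\partial_1U]$ are dual in dimension $\dim U$ \cite[Ch.~18]{MS}.

A \emph{quadratic complex} of dimension $m$ is a finite $C$ with $\psi\in\Omega^{\infty+m}Q(C)$ whose transfer $\tr\psi\colon C^*\to C$ is an equivalence. Suppose given $f\colon C\to D$ and a null-homotopy of $f_*\psi$. Then \emph{surgery} produces a quadratic complex $C'$, the homology of $D^*\to C\to D$, and a cobordism $\cofib(D^*\to C)$ from $C$ to $C'$. We call $f$ a \emph{null-cobordism} if $C'=0$. A null-cobordism of $0$ is a quadratic complex of dimension $m+1$. See \cite{R80,Lurie,CDH} for surgery and for unions of cobordisms.

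A finite $C$ has \emph{dimension $\le a$} if $C^*$ is $(m-a)$-connective. It has \emph{width $\le c$} if it is $(m/2-c)$-connective and of dimension $\le m/2+c$. Here $c$ is always a positive integer, and then $C$ has a cell structure with cells in this range. Duals, cofibers, surgeries and unions increase width by at most $2$.

\begin{lemma}\label{basechange}
Let $\kappa\colon S\to S'$ be $(2c+3)$-connected and compatible with $\nu$. Finite objects and quadratic complexes of width $\le c$ over $S'$ are induced from ones of width $\le c$ over $S$. If $C$ has width $\le c$, every null-cobordism of $\kappa_!C$ of width $\le c$ is induced from one of $C$.
\end{lemma}
\begin{proof}
The map $\Sigma^\infty_+\Omega S\to\Sigma^\infty_+\Omega S'$ is $(2c+2)$-connected. By induction on cells, $\kappa_!$ is $2$-connected on $\map(C,C')$ and on $\Sigma^{-m}\beta(C,C')$ for objects of width $\le c$, and hence on $\Sigma^{-m}Q(C)$. So attaching maps, maps, forms and null-homotopies lift. Finally, $\kappa_!$ commutes with duality and detects equivalences of finite objects, by the Hurewicz theorem.
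\end{proof}

The Freudenthal theorem, applied cell by cell, gives the following.

\begin{lemma}\label{desuspend}
Let $m$ be large compared with $c$. A finite object of width $\le c$ over $S$ is $\Sigma^\infty_SA$ for a retractive space $A$ which is a fiberwise suspension and has finitely many relative cells, of dimensions in $[m/2-c,m/2+c]$. If $A'$ is retractive and $A'\to S$ is $(m/2-c)$-connected, every map $\Sigma^\infty_SA\to\Sigma^\infty_SA'$ comes from a map $A\to A'$. If $A'$ is of the same kind as $A$, this map can be taken to be a suspension.\qed
\end{lemma}

\subsection{Finiteness over the base}
Let $S=B\times X'$ with $X'$ simply connected, let $p\colon S\to B$ be the projection, and let $\iota\colon B\to S$ be the inclusion at a basepoint of $X'$. Write $\cH_*(C)$ for the integral homology of a stalk of $p_!C$. It is a graded $\pi$-module, and $\cH_*(\bS[U])$ is the homology of the homotopy fiber of $U\to B$. A finite $C$ is \emph{$B$-finite} if $\cH_*(C)$ is a finitely generated abelian group.

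The $B$-finite objects are closed under cofibers. They are also closed under duality. Indeed, $H\Z\otimes p_!$ preserves duality, and $\colim_B\simeq\Sigma^b\lim_B$ shows that the dual of a local system on $B$ with perfect stalks is its stalkwise dual shifted by $m-b$. In particular a $B$-finite quadratic complex has a class $w(C)\in W_{m-b}(B)$, represented by $\cH_{(m-b)/2}(C)\otimes\Q$. As usual, $w$ is invariant under $B$-finite cobordisms.

\section{Quadratic complexes that are finite over the base}\label{sec:alg}

The aim of this section is the following theorem. It is essential that $c'$ does not depend on $m$.

\begin{thm}\label{algebra}
For every $c$ there is a $c'\ge c$, depending only on $b$ and $c$, such that the following hold over $Y$.
\begin{enumerate}
\item If $C$ is a $B$-finite quadratic complex of dimension $m$ and width $\le c$ with $w(C)=0$, then some $2^aC$ has a $B$-finite null-cobordism of width $\le c'$.
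\item For every $w\in W_{m+1-b}(B)$, some $2^aw$ is the class of a $B$-finite quadratic complex of dimension $m+1$ and width $\le c'$.
\end{enumerate}
\end{thm}

Put $l=c+1$ and $X_0=BSO(2l+1)$. By Lemma~\ref{basechange} we may work over $B\times X_0$. In this section \emph{bounded} means bounded in terms of $b$ and $c$.

\subsection{Rational null-cobordisms}
Let $\cT$ be the category of bounded below local systems of rational chain complexes on $B\times X_0$ for which $\cH_*$ is finite-dimensional and contains an invariant lattice. Since $X_0$ is simply connected and $B$ is finite, its objects are compact. It is closed under cofibers, retracts and duals, and it contains the rationalizations of the $B$-finite objects. In $\cT$, a quadratic structure is determined by the homotopy class of its transfer.

\begin{lemma}\label{unique}
Two quadratic complexes in $\cT$ with the same underlying object $C$ and the same form on $\cH_*(C)$ are isometric.
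\end{lemma}
\begin{proof}
The forms differ by a self-adjoint automorphism $1+e$, where $e$ is zero on $\cH_*(C)$. The telescope of $e$ is bounded below and has $\cH_*=0$, so it vanishes. As $C$ is compact, $e$ is nilpotent. The binomial series for $(1+e)^{1/2}$ is then an isometry.
\end{proof}

We use the Koszul dual description of $\cT$; compare \cite{GS}. Let $R=C^*(X_0;\Q)\simeq\Q[p_1,\dots,p_l]$ and $g=\dim SO(2l+1)$. Rational local systems on $X_0$ with finite-dimensional stalks are generated by the unit, so taking cochains is a symmetric monoidal equivalence from them to perfect $R$-modules. It sends a $0$-cell to $\Sigma^g\Q$, and on compact objects it agrees with chains shifted by $g$. Hence $C\mapsto M=p_*C$ identifies $\cT$ with the local systems on $B$ of $R$-modules whose homology is finite-dimensional and contains an invariant lattice. Moreover
\[
H_*(M)=\cH_{*-g}(C),\qquad \beta(C,C')\simeq\Sigma^{b-g}\lim\nolimits_B(M\otimes_RM').
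\]
So a quadratic complex is an $M$ with a nondegenerate pairing $\phi\colon M\otimes_RM\to\Sigma^{m-b+g}R$, symmetric up to a fixed sign. The objects $\iota_!C_0$ correspond to the modules restricted along $R\to\Q$.

\begin{lemma}\label{rational}
A quadratic complex $C$ in $\cT$ of width $\le c$ with $w(C)=0$ has a null-cobordism in $\cT$ of bounded width.
\end{lemma}
\begin{proof}
We first remove the action of one variable $s=p_i$. We work with all local systems of perfect $R$-modules, write $(-)^\vee$ for the linear dual, and suppress shifts. A possibly degenerate form $\lambda\colon F\to F^\vee$ has a nondegenerate boundary $\partial\lambda$ with underlying object $\cofib(\lambda)$ \cite{R80}. For $u\colon F\to F$, the object $\partial(u^\vee\lambda u)$ is filtered with quotients $\cofib(u)$, $\cofib(\lambda)$, $\cofib(u^\vee)$, and surgery on $\cofib(u)$ gives a cobordism from it to $\partial\lambda$.

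Write $R=R'[s]$. Let $M_0$ be $M$ regarded as an $R'$-module, let $\tau$ be the action of $s$ on $M_0$, and put $F=M_0[s]$. Then $M=\cofib(s-\tau\colon F\to F)$. Dualizing identifies $\Sigma M^\vee$ with the $R'$-dual of $M_0$, and $\phi$ becomes a nondegenerate $R'$-bilinear pairing $\phi_0$ on $M_0$. In other words, $\phi$ lifts uniquely to $R[s^{-1}]/R$, and $\phi_0$ is its residue. So $\phi_0$ has the same symmetry as $\phi$, and $\tau$ is self-adjoint.

The boundary of the form $\phi_0(s-\tau)$ on $F$ has underlying object $M$. Its homology is a quotient of that of $F$, so its form on homology is $\phi_0$, up to a universal sign which we absorb into $\phi_0$. By Lemma~\ref{unique}, this boundary is isometric to $(M,\phi)$.

Since $s^k$ is a map $C\to\Sigma^{4ik}C$, we have $\tau^{c+1}=0$. Put
\[
u=\sum_{k=0}^{c}\binom{1/2}{k}(-\tau)^ks^{c-k}.
\]
This is self-adjoint, and $su^2=s^{2c}(s-\tau)$. So the pullback of $\phi_0s$ along $u$ is the pullback of $\phi_0(s-\tau)$ along $s^c$. Both $u$ and $s^c$ are monic of degree $c$ in $s$, so their cofibers have homology $\bigoplus_{k<c}s^kH_*(M_0)$. Hence they lie in $\cT$ and have bounded width. We obtain a cobordism of bounded width in $\cT$ from $(M,\phi)$ to $\partial(\phi_0s)$, whose underlying object is $M_0$ with $s$ acting trivially.

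Doing this for $p_1,\dots,p_l$ in turn, we may assume that the underlying object of $C$ is $\iota_!C_0$. Then $C_0=p_!C$ is a quadratic complex over $B$, and by Lemma~\ref{unique} the structure on $C$ is induced from it. It remains to treat $C_0$.

Put $e=(m-b)/2$. After adding a form with a Lagrangian, we may assume that $\cH_e(C_0)$ has an invariant Lagrangian $\Lambda$; both are zero if $e$ is not an integer. Let $D_0=(\tau_{\le e}C_0)/\Sigma^e\Lambda$. The group $\pi_{2e}\lim_B(D_0\otimes D_0)$ embeds in $(\cH_e/\Lambda)^{\otimes2}$, where the image of the form vanishes. For any null-homotopy, $D_0^*\to C_0\to D_0$ is short exact on homology, so it is a null-cobordism.
\end{proof}

\subsection{Integral models}
Call an object of $\cT$ \emph{integral} if it is the rationalization of a $B$-finite object of bounded width. A map of integral objects has an integral multiple, so its cofiber is integral. It follows that retracts of integral objects are closed under extensions, with no increase in the bound.

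\begin{lemma}\label{integral}
Every object of $\cT$ of bounded width is a retract of an integral object.
\end{lemma}
\begin{proof}
For a bounded $k$, every $p_i^k$ acts as zero on $M$. So a bounded shift of $M$ is a retract of $M\otimes_RR/(p_1^k,\dots,p_l^k)$. This is an iterated extension of bounded shifts of $M\otimes_R\Q$, which corresponds to some $\iota_!C_0$. Filtering $C_0$ by its homology, we are reduced to the following claim: for a lattice $\Lambda$ of rank $n$, the module $\Lambda\otimes\Q$ is a retract of the rationalization of a local system on $B$ whose stalk is a finite sum of copies of $\bS$.

The spectrum $\tau_{\le b}\bS$ is the fiber of a map $H\Z\to\Sigma\tau_{[1,b]}\bS$. This map has finite order, so it factors through some $H\Z/q$. Over a finite cover $B'$ on which $\Lambda/q$ is trivial, take the fiber of
\[
H\Lambda\to(H\Z/q)^n\to(\Sigma\tau_{[1,b]}\bS)^n.
\]
It is a local system with stalk $(\tau_{\le b}\bS)^n$ and $\pi_0=\Lambda$. Since $\dim B'=b$, it lifts to one with stalk $\bS^n$. The pushforward of this lift to $B$ rationally contains $\Lambda\otimes\Q$ as a retract.
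\end{proof}

\subsection{Torsion complexes}

\begin{lemma}\label{torsion}
Let $(C,\psi)$ be a quadratic complex with $C\otimes\Q=0$. For some power $n$ of $2$, the complexes $n(C,\psi)$ and $n(C,-\psi)$ are isometric. Hence $2nC$ has a null-cobordism with underlying object $nC$.
\end{lemma}
\begin{proof}
The identity of $C$ has finite order, so $C$ is the orthogonal sum of its odd and $2$-primary parts. We treat these separately. Let $\phi=\tr\psi$, and let $\psi'$ be its image in $\pi_mQ(C)$. Choose $q$, odd or a power of $2$ respectively, which annihilates $\mathrm{id}_C$ and $\psi$. An integer $a$ acts by $a_*\psi=a\psi+\binom a2\psi'$. So an integer matrix $A=(a_{ji})$ of size $n$ takes the form on $nC$ to one with diagonal and off-diagonal components
\[
\Big(\sum_ia_{ji}\Big)\psi+\frac12\Big(\sum_ia_{ji}^2-\sum_ia_{ji}\Big)\psi',\qquad \Big(\sum_ia_{ji}a_{ki}\Big)\phi .
\]

If $q$ is odd, then $\psi'=2\psi$. Write $q-1$ as a sum of four squares and take the corresponding quaternion matrix, for which $AA^T=(q-1)I$.

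If $q$ is a power of $2$, start with the zero matrix of size $1$ and iterate
\[
A\mapsto\begin{pmatrix}A&A+I\\A-I&-A\end{pmatrix}.
\]
This classical construction gives a skew matrix of size $n=2q$ with off-diagonal entries $\pm1$ and $AA^T=(2q-1)I$. Conjugate it by a diagonal sign matrix so that its first row is $(0,1,\dots,1)$. That row has sum $2q-1$, and by orthogonality all other rows have sum $-1$.

In both cases the components above are $-\psi$ and $0$, and $A$ is invertible modulo $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{algebra}]
In case (1), let $f\colon C\otimes\Q\to D$ be given by Lemma~\ref{rational}. In case (2), let $C=0$, and let $D$ be $\iota_!$ of a form representing $w$, placed in the middle degree.

Add the hyperbolic complex $\Sigma D\oplus D^*$ of dimension $m+1$ to two copies of $D$. This gives a rational null-cobordism of $2C$ with underlying object
\[
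D'=(D\oplus\Sigma D)\oplus(D\oplus D^*).
\]
By Lemma~\ref{integral}, the first summand is the cofiber of an idempotent of an integral object. The second is the fiber of $(f,0)\colon C\otimes\Q\to D\oplus\Sigma D$. So $D'$ is the rationalization of a $B$-finite $\tilde D$ of bounded width, that is,
\[
D'=\colim(\tilde D\xrightarrow{2}\tilde D\xrightarrow{3}\cdots).
\]
Since $C$ is compact and $Q$ preserves filtered colimits, the map $2C\to D'$ and the null-homotopy lift to a finite stage. Surgery on this lift gives a $B$-finite complex $C'$ with $C'\otimes\Q=0$. Take $2n$ copies of the trace and close them off by Lemma~\ref{torsion}. The result is a $B$-finite null-cobordism of $4nC$ of bounded width, whose rationalization is $2nD'$. In case (2) its Witt class is $\pm4nw$.
\end{proof}

\section{Realizing algebraic null-cobordisms}\label{sec:real}

In this section $K$ is a connected finite complex with an oriented stable bundle $\nu$, and $m$ is large compared with $c$ and $\dim K$. We work over $K$ and write $\bS_K=\bS[K]$.

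\subsection{The stable Hopf invariant}
Let $A$ be a pointed space, $C=\Sigma^\infty A$, and $\Delta\colon C\to C\otimes C$ the reduced diagonal. For $x\in\Omega^\infty C$, the points $x\otimes x$ and $\Delta x$ lie in the genuine $C_2$-fixed points of $\Sigma^\infty(A\wedge A)$, and they have the same image in the geometric fixed points. Their difference defines a natural map
\[
\eta\colon\Omega^\infty C\to\Omega^\infty(C\otimes C)_{hC_2}
\]
with the following properties \cite{CR,Klein,Milgram}.
\begin{enumerate}
\item[(H1)] There is a natural homotopy $\tr\eta(x)\simeq x\otimes x-\Delta x$.
\item[(H2)] The restriction $\eta|_A$ has a natural null-homotopy, whose transfer is the one given by the equality $x\otimes x=\Delta x$ for $x\in A$.
\item[(H3)] If $A$ is $k$-connected, $k\ge1$, then $A\to\fib(\eta)$ is $3k$-connected.
\end{enumerate}
The first two hold by construction. The third is the metastable EHP sequence: $\fib(\eta)$ is the second Goodwillie approximation of the identity. To compare second derivatives, note that by (H1) and (H2) the Whitehead product is sent to the reduced diagonal of the top cell of a product of two spheres. By naturality, all of this applies fiberwise over $K$.

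\subsection{Narrow manifolds}
Call a closed $m$-manifold $V$ with a normal map $r\colon V\to K$ \emph{$c$-narrow} if $r$ is $(m/2-c)$-connected. Choose a homotopy section $s\colon K\to V$. Dualizing gives $r^*\colon\bS_K^*\to\bS[V]$ and $s^*\colon\bS[V]\to\bS_K^*$. Let
\[
x\colon\bS[V]\to C(V):=\cofib\big((s,r^*)\colon\bS_K\oplus\bS_K^*\to\bS[V]\big)
\]
be the quotient map. We have $rs=1$ and $s^*r^*=1$, and $s^*s=0$ for dimension reasons. So the duality of $V$ is nondegenerate on $\bS_K\oplus\bS_K^*$. It follows that
\begin{equation}\label{split}
(r,s^*,x)\colon\bS[V]\to\bS_K\oplus\bS_K^*\oplus C(V)
\end{equation}
is an equivalence and that $x_*\Delta[V]$ is nondegenerate. Being $(m/2-c)$-connective and self-dual, $C(V)$ has width $\le c$.

For any $G$, evaluation on $[V]$ gives a map
\[
\ev\colon\map(\bS[V],G)\to\Sigma^{-m}\langle G\rangle=\map(\bS_K^*,G),
\]
which is restriction along $r^*$. By Lemma~\ref{desuspend}, write $C(V)=\Sigma^\infty_KA$ with $A$ a suspension. Viewing $x$ as a section over $V$, we obtain $\eta(x)\colon\bS[V]\to C(V)^{\otimes2}_{hC_2}$, and we put $\psi=\ev\eta(x)$. The reduced diagonal of a suspension is canonically null, so (H1) gives $\tr\psi\simeq x_*\Delta[V]$. Thus $(C(V),\psi)$ is a quadratic complex.

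\begin{lemma}\label{sum}
For $\mu\ge1$ there is a normal bordism $U$ over $K$ from $\mu$ copies of $V$ to a $c$-narrow manifold $V'$, such that $U\simeq V\cup_K\dots\cup_KV$ and $C(V')$ is isometric to $\mu C(V)$.
\end{lemma}
\begin{proof}
The space $V\cup_K\dots\cup_KV$ is obtained from the disjoint union by attaching cells of dimension $\le\dim K+1$. Let $U$ be the trace of the corresponding surgeries \cite[Theorem~1.2]{Wall70}. Then $V'\to U$ is $(m-\dim K-1)$-connected, so $V'$ is $c$-narrow.

The maps $x$ on the copies of $V$ glue to $y\colon\bS[U]\to\mu C(V)$. Since $\ev$ is invariant under bordism, $y|_{V'}$ vanishes on $\bS_K^*$, and it vanishes on $\bS_K$ for dimension reasons. The induced map $C(V')\to\mu C(V)$ is $(m-\dim K-1)$-connected. Both objects have width $\le c$, so it is an equivalence. Desuspend $C(V')$ by the wedge of $\mu$ copies of $A$. Evaluating $\eta(y)$ on the two ends of $U$ shows that the equivalence is an isometry.
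\end{proof}

\begin{prop}\label{realize}
Let $V$ be $c$-narrow, let $H$ be a normal null-bordism of $V$ over $K$, and let $f\colon C(V)\to D$ be a null-cobordism of width $\le c$. Then there is a Poincar\'e pair $(P,V)$ over $K$, with $P$ retractive and $\Sigma^\infty_KP=D$. It receives a degree one normal map $(H',V)\to(P,V)$, where $H'$ is bordant to $H$ over $K$ relative to $V$.
\end{prop}
\begin{proof}
By Lemma~\ref{desuspend}, realize $f$ by a fiberwise suspension $A\to P$. Then $\ev\eta(fx)=f_*\psi$. The object $G=D^{\otimes2}_{hC_2}$ is $(m-2c)$-connective, so the fiber $\map(\bS_K\oplus C(V),G)$ of $\ev$ is simply connected. Hence the given null-homotopy of $f_*\psi$ lifts to one of $\eta(fx)$. Since $m<3(m/2-c-1)$, property (H3) gives a map $g\colon V\to P$ over $K$ which stabilizes to $fx$ and induces this null-homotopy.

We have $\bS[P]=\bS_K\oplus D$ and $g_*=(r,fx)$. The normal bordism class of $g$ lies in $\pi_m\langle\bS_K\rangle\oplus\pi_m\langle D\rangle$. Its first component vanishes because of $H$, and its second is $fxr^*=0$. So $g$ extends to a normal map $H'\to P$. After adding a closed manifold that maps to $K\subset P$, we may assume that $H'$ is bordant to $H$ over $K$.

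It remains to check duality. The class $[H']$ is a null-homotopy of $g_*[V]$. Its diagonal defines a map $\delta\colon\bS[P]^*\to\fib(g_*)$, which induces cap product with $[H']$ on homology with local coefficients. By \eqref{split} it has the form
\[
\delta\colon\bS_K^*\oplus D^*\to\bS_K^*\oplus\fib(f).
\]
The component $\bS_K^*\to\bS_K^*$ is $s^*r^*=1$, and $D^*\to\bS_K^*$ is null for dimension reasons. The component $D^*\to\fib(f)$ is defined by the null-homotopy in $\beta(D,D)$ obtained by applying the reduced diagonal of $P$ to $[H']$. That diagonal is canonically null. So this null-homotopy does not depend on $[H']$, and it is the evaluation on $[V]$ of
\[
(g\otimes g)\Delta_V=\Delta_Pg\simeq0 .
\]
By (H2) and the choice of $g$, this is the transfer of the given null-homotopy of $f_*\psi$. Since $f$ is a null-cobordism, $D^*\to\fib(f)$ is an equivalence, and hence so is $\delta$.
\end{proof}

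\section{From bordisms to Poincar\'e fibrations}\label{sec:fib}

\subsection{Tame bundles}
Let $E\to B$ be a bundle with closed fibers and total space of dimension $m$. We map $E$ to $Y$ by the projection and the normal Gauss map, and put $h=\lfloor m/2\rfloor$.

\begin{defn}
The bundle $E$ is \emph{$c$-tame} if there is a $B$-finite object $S$ over $Y$ of dimension $\le h$ and a map $S\to\bS[Y,E]$ with $(m/2-c)$-connective cofiber.
\end{defn}

\begin{lemma}\label{tameproduct}
If $E$ has fiber dimension $d$, then $E\times N$ is $(2b+d)$-tame for every closed manifold $N$. The empty bundle is $b$-tame in every dimension.
\end{lemma}
\begin{proof}
Here $m=b+d+\dim N$. Put $J=B\times X^{(h-b)}$ and $E'=E\times N^{(h-2b-d-1)}$. Since $\dim E'<h-b$, the map $E'\to Y$ factors through $J$. Take $S=\bS[J,E']$. The cofiber of $S\to\bS[Y,E\times N]$ is built from $\bS[Y,J]$ and $\Sigma\bS[E\times N,E']$, which are both $(h-2b-d+1)$-connective. For the empty bundle take $S=\bS[J]$.
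\end{proof}

\begin{lemma}\label{tamesurface}
Over a closed oriented surface of positive genus, every bundle is $2$-tame.
\end{lemma}
\begin{proof}
We construct $B$-finite objects $S_i$ of dimension $\le i+1$ and maps $S_i\to\bS[Y,E]$ with $i$-connective cofiber $G_i$. We begin with $S_0=0$ and stop at $i=h-1$.

The homotopy groups of the stalks of $G_i$ are finitely generated. The $\pi$-module $\pi_iG_i$ is a quotient of a lattice $\Lambda$: if $q$ annihilates its torsion, pull back a permutation lattice mapping onto $\pi_iG_i/q$. As $\dim B=2$, the lattice is $\pi_0$ of a local system $\bS\Lambda$ of sums of spheres. If the surjection is induced by a map $\Sigma^i\iota_!\bS\Lambda\to G_i$, we let $S_{i+1}$ be the pullback of this map to $\bS[Y,E]$. The only obstruction to such a map lies in $H^2(B;M)\cong M_\pi$, where $M=\Hom(\Lambda,\pi_{i+1}G_i)$.

To kill it, choose a map $B\to S^1$ and $\gamma\in\pi$ mapping to a generator $z$ of $\pi_1S^1$. Choose a monic integer polynomial $F$ with constant term $\pm1$ and $F(\gamma)=0$ on $M$, and put $U=\Z[z]/((z-1)F(z))$. The augmentation $U\to\Z$ is realized over $S^1$ by a map $\bS U\to\bS$. Replacing $\bS\Lambda$ by $\bS\Lambda\otimes\bS U$ maps the obstruction to $\Hom(U,M)_\pi$. For $v\in M$, define a sequence by $f_0=0$ and $f_n=\gamma f_{n-1}-v$. Its differences are $f_{n+1}-f_n=-\gamma^nv$, so $z^n\mapsto f_n$ defines $f\in\Hom(U,M)$. The image of $v$ in $\Hom(U,M)$ is $\gamma f-f$. So the obstruction now vanishes.
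\end{proof}

\subsection{Making the homotopy fiber finite}

\begin{defn}
A \emph{model} of fiber dimension $e$ with boundary the bundle $E$ is a degree one normal map $(Z,E)\to(P,E)$ from a $(b+e)$-manifold to a Poincar\'e pair, together with a map $P\to B$ extending the projection of $E$. We require the homotopy fiber of $P\to B$ to be simply connected with finitely generated total homology. We also require $Z\to P$ to be the identity on a copy of $B\times D^e$ embedded in both interiors, on which $P\to B$ is the projection.
\end{defn}

The last condition allows us to form fiberwise connected sums of models.

\begin{thm}\label{finite}
Let $m$ be large compared with $b$ and $c$. Let $Z$ be an $(m+1)$-manifold over $B$ whose boundary is a $c$-tame bundle $E$, possibly empty, with $w(E)=0$. Then some $2^aZ$ is bordant over $B$, relative to its boundary, to the source of a model.
\end{thm}
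\begin{proof}
By surgery below the middle dimension, assume that the normal map $Z\to Y$ is $h$-connected. Write $(-)^\dagger$ for duality in dimension $m+1$.

\emph{Step 1: locating the failure of finiteness.} The map $S\to\bS[Y,E]$ given by tameness lifts to $\bS[Z,E]$. The cofiber $G$ of the lift is $(m/2-c)$-connective. Dualizing gives a cofiber sequence
\[
G^\dagger\to\bS[Z]\to S^\dagger,
\]
where $G^\dagger$ has dimension $\le h+c+1$, and $S^\dagger$ is $B$-finite and $(h+1)$-connective. The composite $G^\dagger\to\bS[Y]$ is $h$-connected, and it factors through $\bS[J]$ for $J=B\times X^{(h+c+2)}$. Put
\[
T=\fib(G^\dagger\to\bS[J]).
\]
Then $T$ has width $\le c_1:=c+b+2$, and it maps to $\fib(\bS[Z]\to\bS[Y])$. The cofiber of $T\to\bS[Z]$ is built from $\bS[J]$ and $S^\dagger$, so it is $B$-finite.

\emph{Step 2: cutting it out.} Let $c'$ be the constant of Theorem~\ref{algebra} for $c_1$. Put $j=2c'+3$ and $K=B\times X^{(j)}$. The complex $K$ does not depend on $m$. Lift $K\to Y$ to $Z$. By Lemmas~\ref{basechange} and~\ref{desuspend}, $T$ is induced from $\Sigma^\infty_KA_T$ for a retractive space $A_T$ of dimension $\le m/2+c_1$. The pullback of $\fib(\bS[Z]\to\bS[Y])$ to $K$ is $\Sigma^\infty_K(K\times^h_YZ)$. So the map from $T$ desuspends to a map $A_T\to Z$ under $K$ and over $Y$, which is $j$-connected.

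We apply the Stallings--Wall embedding theorem \cite{Wall66}. It says that a $(2k-n+1)$-connected map from a finite $k$-complex to an $n$-manifold, $k\le n-3$, is homotopic to an equivalence onto a compact codimension zero submanifold $H$ with $\pi_1\partial H\cong\pi_1H$. As $j\ge2c_1$, we obtain $H\subset\operatorname{int}Z$ with $H\simeq A_T$. Its normal map to $Y$ factors through $K$, and by duality $V=\partial H$ is $c_1$-narrow.

Let $Z^\circ=Z\setminus\operatorname{int}H$. The object $\bS[Z^\circ,V]=\cofib(\bS[K]\oplus T\to\bS[Z])$ is $B$-finite. So is its dual $\bS[Z^\circ,E]$, and therefore so are $\bS[Z^\circ]$, $\bS[V]$ and $C(V)$. The summands $\bS_K$ and $\bS_K^*$ of $\bS[V]$ do not contribute to the middle homology. Hence $w(C(V))=w(E)=0$.

\emph{Step 3: filling in.} By Theorem~\ref{algebra} and Lemma~\ref{basechange}, there is a $\mu=2^a$ such that $\mu C(V)$ has a $B$-finite null-cobordism over $K$ of width $\le c'$. Take $U$ and $V'$ from Lemma~\ref{sum}. Apply Proposition~\ref{realize} to $V'=\partial(\mu H\cup U)$ to obtain $(H',V')\to(P',V')$. Consider the degree one normal map
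\[
Z'=\mu Z^\circ\cup\overline U\cup H'\longrightarrow P=\mu Z^\circ\cup\overline U\cup P'.
\]
Since $H'$ is bordant to $\mu H\cup U$, the manifold $Z'$ is bordant to $\mu Z$. Every piece of $P$ is $B$-finite. The pieces and the hypersurfaces between them all have fundamental group $\pi$, and they are glued along a tree, so $\pi_1P=\pi$. The composite $B\to K\to V$ is a homotopy section of $P\to B$, so the homotopy fiber is simply connected. By general position this section embeds in $Z^\circ$, with trivial normal bundle because $B$ is stably parallelizable. After a homotopy of $P\to B$ we have a model.
\end{proof}

\begin{cor}\label{closedmodels}
Let $e$ be large compared with $b$. For every $(\alpha,w)\in MSO^{-e}(B)\times W_e(B)$ there is a closed model $Z\to P$ with $([Z],w(P))=2^a(\alpha,w)$ for some $a$.
\end{cor}
\begin{proof}
The pairs $([Z],w(P))$ form a subgroup, by connected sum and reversal of orientation. By Theorem~\ref{finite} for the empty bundle, its projection to the first factor is onto after inverting $2$. So it suffices to realize $(0,2^aw)$.

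Put $m+1=b+e$. By Theorem~\ref{algebra}(2) and Lemma~\ref{basechange}, $2^aw=w(D)$ for a $B$-finite complex $D$ of width $\le c'$ over $K=B\times X^{(2c'+3)}$. Let $H$ be an $(m+1)$-dimensional thickening of $K$ with normal bundle $\nu$. Then $C(\partial H)=0$, and $D$ is a null-cobordism of it. Proposition~\ref{realize} gives a model $H'\cup\overline H\to P'\cup\overline H$ whose source bounds. The description of $\delta$ in that proof shows that the middle form of its fiber is that of $D$, up to sign.
\end{proof}

\section{From Poincar\'e fibrations to smooth bundles}\label{sec:bundles}

\subsection{Block bundles}
Let $Z\to P$ be a model of fiber dimension $e\ge6$, and replace $P\to B$ by a fibration containing $E$. Its fiber is a Poincar\'e pair, since the base and total space satisfy duality and the fiber is finite \cite[Theorem~G]{KQS}. Make $Z\to B$ transverse to a triangulation. Over each simplex we obtain a simply connected surgery problem. Together these form a simplicial map to Quinn's surgery space, with homotopy class $\vartheta\in L^q(\Z)^{-e}(B)$. We use three standard properties.
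\begin{enumerate}
\item[(Q1)] If $\vartheta=0$, then $Z$ is normally bordant relative to $E$ to a smooth block bundle that is fiber homotopy equivalent to $P$ and has boundary $E$ \cite{Casson,Q70,BLR}.
\item[(Q2)] The class $\vartheta$ is additive under fiberwise connected sum, since over each simplex the sum is normally bordant to the disjoint union.
\item[(Q3)] For a closed model, the image of $\vartheta$ in $L^{-e}(B)$ is $\sigma[Z]-\sign w(P)$.
\end{enumerate}
For (Q3), the symmetrization of a surgery obstruction is, over each simplex, the difference of the symmetric signatures of source and target \cite{R80,R92}. The source contributes $\sigma[Z]$. The target contributes the local system of rational chains of the fiber, which surgery on its truncation reduces to the middle homology.

\begin{prop}\label{block}
Let $d$ be large compared with $b$ and $c$, and such that \eqref{onto} holds in degrees $d$ and $d+1$.
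\begin{enumerate}
\item Every element of $\cA_d(B)$, multiplied by some power of $2$, is the pair of invariants of a block bundle with closed simply connected fibers.
\item If $E$ is a $c$-tame bundle of fiber dimension $d$ with $\alpha(E)=0$ and $w(E)=0$, then some $2^aE$ bounds a block bundle with simply connected fibers.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Realize a multiple by Corollary~\ref{closedmodels}. By (Q3), the order of $\vartheta$ is a power of $2$. Apply (Q2) and (Q1).

(2) By Theorem~\ref{finite}, a multiple of $E$ bounds a model. Let $\vartheta$ be its obstruction. By \eqref{onto}, Corollary~\ref{closedmodels} and (Q3), there is a closed model whose obstruction in $L^{-d-1}(B)$ is $-2^k\vartheta$ for some $k$. Its connected sum with $2^k$ copies of the first model has an obstruction whose order is a power of $2$. Again apply (Q2) and (Q1).
\end{proof}

\subsection{Smooth bundles}
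The next lemma is a consequence of classical pseudoisotopy theory.

\begin{lemma}\label{straighten}
Let $Z\to B$ be a block bundle whose boundary is a smooth bundle $E$, and whose fiber $F$ has dimension large compared with $b$.
\begin{enumerate}
\item If $N$ is closed and connected with $\chi(N)=0$, then for some $r$ the block bundle $Z\times N^r$ is concordant, relative to $E\times N^r$, to a smooth bundle.
\item If $b\le2$ and $F$ is simply connected, then $Z$ itself is concordant relative to $E$ to a smooth bundle.
\end{enumerate}
\end{lemma}
\begin{proof}
This is a lifting problem with fiber $\widetilde{\Diff}_\partial(F)/\Diff_\partial(F)$. That space is connected. Its $k$th homotopy group has a filtration of length $k$ whose quotients are subquotients of the groups $\pi_iC(F\times I^{k-1-i})$, where $C(-)$ denotes the concordance space \cite[\S2]{Hatcher}. The filtration is by the number of coordinates of $I^k$ that a diffeomorphism of $F\times I^k$ preserves, so crossing with $N$ respects it.

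These concordance groups are stable by \cite{Igusa}. By the product formula \cite[Appendix~I]{Hatcher}, \cite{BL}, crossing with $N$ acts on them as $\chi(N)$ times the map induced by $F\subset F\times N$, hence as zero. So crossing with $N^k$ kills the $k$th homotopy group, and (1) follows by induction over the skeleta of $B$. In case (2), $\pi_0C(F)=0$ by Cerf's theorem \cite{Cerf}. The fiber is then simply connected and there is no obstruction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $4$ divides $n=\dim N$, since otherwise $2N$ bounds and both sides vanish. By taking connected sums with $S^1\times S^{n-1}$ and $S^2\times S^{n-2}$, represent $2[N]$ by a connected manifold $N'$ with $\chi(N')=0$. Surjectivity follows from Proposition~\ref{block}(1) and Lemma~\ref{straighten}(1), applied to $N'$.

An element of the kernel, multiplied by powers of $2$ and $N$, is represented by a bundle $E$ with $\alpha(E)=0$ and $w(E)=0$. By Lemma~\ref{tameproduct}, all the bundles $E\times N^r$ are $c$-tame for one and the same $c$. So for large $r$, Proposition~\ref{block}(2) shows that $2^aE\times N^r$ bounds a block bundle. By Lemma~\ref{straighten}(1), its product with a power of $N'$ bounds a smooth bundle.
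\end{proof}

\begin{proof}[Proof of Theorem~\ref{surfaces}]
Combine Lemma~\ref{tamesurface}, Proposition~\ref{block} and Lemma~\ref{straighten}(2). Here $b=c=2$ and \eqref{onto} holds for all $d\ge 0$, so the bound on $d$ does not depend on the genus.
\end{proof}

\section{Cut-and-paste invariants and the cobordism category}\label{sec:SK}

In this section $B$ is any connected finite complex. Corners are smoothed without comment. Both remaining theorems use the following elementary fact.

\begin{lemma}\label{valuation}
Let $v$ be a diffeomorphism invariant of compact oriented $n$-manifolds, $n\ge1$, with values in an abelian group. Suppose that $v(\varnothing)=0$, and that
\[
v(A)=v(A_1)+v(A_2)-v(A_0\times I)
\]
whenever a neat hypersurface $A_0$ cuts $A$ into $A_1$ and $A_2$. Then $v(A)=\chi(A)v(D^n)$.
\end{lemma}
\begin{proof}
Cutting along equators gives the formula for $S^i\times D^{n-i}$, by induction on $i$. So attaching an $i$-handle changes $v$ by $(-1)^iv(D^n)$.
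\end{proof}

\subsection{The cut-and-paste groups}
The group $SK_d(B)$ is the Grothendieck group of bundles with closed $d$-dimensional fibers, modulo cutting along a fiberwise hypersurface and regluing by a fiberwise diffeomorphism. These groups form a module over the classical ring $SK_*$.

For a bundle $V$ whose fibers have boundary, let $w(V)$ be the class of the intersection form modulo its radical. Novikov's proof of additivity is a reduction by the image of the homology of the hypersurface. That subspace is $\pi$-invariant, so $w$ is additive under gluing along closed fiberwise hypersurfaces. In particular it is a cut-and-paste invariant.

\begin{proof}[Proof of Theorem~\ref{SK}]
Let $\Pi'$ be an $8$-manifold with Euler characteristic $0$ and signature $2$. Then $[\Pi]^2=2[\Pi']$ in $SK_8$ \cite{KKNO}, so $2$ is invertible in $SK_*(B)[\Pi^{-1}]$.

Let $V$ be a bundle with boundary, and put $v(A)=[\partial(V\times A)]\in SK_*(B)$ for a $4$-manifold $A$. Suppose that $A_0$ cuts $A$ into $A_1$ and $A_2$. Remove $V\times A_0$ from both bundles $\partial(V\times A_i)$. Gluing the two remainders gives $\partial(V\times A)$, and gluing the two removed pieces gives $\partial(V\times A_0\times I)$. So Lemma~\ref{valuation} applies, and $[\partial V\times\Pi]=0$. With Theorem~\ref{main} we obtain a surjection
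\[
\cA_*(B)[\Pi^{-1}]\cong\Of_*(B)[\half,\Pi^{-1}]\longrightarrow SK_*(B)[\Pi^{-1}].
\]
Its composite with $w$ is the projection to $W_*(B)[\half]$, which is onto by \eqref{onto}. It remains to show that each element $(\alpha,0)$ maps to zero.

Let $u\in MSO^1(S^1)$ be the suspension class. Since $\sigma\alpha=0$, the pair $(\alpha\times u,0)$ lies in $\cA_*(B\times S^1)[\Pi^{-1}]$. By Theorem~\ref{main} it is realized, up to powers of $2$ and $\Pi$, by a bundle $E\to B\times S^1$. Regarded as a bundle over $B$, this has Pontryagin--Thom class $\pm\alpha$, up to the same powers. It is a fiberwise mapping torus, so it is cut-and-paste equivalent to a product $E_0\times S^1$. That product is zero in $SK_*(B)$, because $SK_1=0$. In particular $w(E\to B)=0$. So $E\to B$ represents a unit multiple of $(\alpha,0)$, and it maps to zero.
\end{proof}

Let $\theta_d$ be the oriented tangential structure $B\times BSO(d)\to B$. By \cite[\S3]{MRS}, the group $K_0^\square(\mathsf{Mfd}^{\theta_d}_\Delta)$ is the cut-and-paste group of bundles whose fibers may have boundary.

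\begin{cor}\label{K0}
Let $V$ and $V'$ be bundles of $d$-manifolds over $B$ with isomorphic boundary bundles. Then $V\times\Pi^r$ and $V'\times\Pi^r$ have the same class in $K_0^\square(\mathsf{Mfd}^{\theta_{d+4r}}_\Delta)$ for some $r$ if and only if $w(V)=w(V')$ in $W_d(B)[\half]$.
\end{cor}
\begin{proof}
The condition is necessary because $w$ is a cut-and-paste invariant. Cutting off a collar shows that $[V]-[V']=[V\cup_\partial\overline{V'}]-[V'\cup_\partial\overline{V'}]$. The Witt class of the right side is $w(V)-w(V')$, so Theorem~\ref{SK} gives the converse.
\end{proof}

\subsection{The homotopy groups of the parametrized cobordism category}
We model $\cC_d(B)$ by the semi-Segal space $\mathrm{Map}(B,N_\bullet\mathsf{Cob}_d)$, and we drop $B$ from the notation. Let $\cC_d^\partial$ be the version for manifolds with boundary \cite{Genauer,RS}. Let $\cC_d^{\mathrm{cut}}$ be the version for manifolds with boundary that are cut by a neat hypersurface into a first and a second piece.

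\begin{lemma}\label{sequences}
Taking the boundary, respectively the hypersurface, gives fiber sequences
\[
|\cC_d|\to|\cC_d^\partial|\to|\cC_{d-1}|,\qquad
|\cC_d^\partial|\times|\cC_d^\partial|\to|\cC_d^{\mathrm{cut}}|\to|\cC^\partial_{d-1}|.
\]
\end{lemma}
\begin{proof}
We use Steimle's theorem \cite[\S2]{Steimle}: if a weakly unital map of weakly unital semi-Segal spaces is both a cartesian and a cocartesian fibration, then realization preserves its levelwise homotopy fibers. As in \cite[\S4]{Steimle}, restriction to a face is such a map. Indeed, let $M$ be an object with face $S$, and let $T$ be a cobordism from $S$ to $S'$. The cylinder on $M\cup_ST$ is a morphism from $M$ to $M\cup_ST$ over $T$. For a further cobordism $T'$, the morphisms $M\to M''$ over $T\cup T'$ and the morphisms $M\cup T\to M''$ over $T'$ are both the fillings of $M\cup T\cup T'\cup\overline{M''}$. So this lift is cocartesian, and cartesian lifts are obtained by reflection. The construction is natural, so it applies to bundles over $B$.

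This gives the first sequence. The category $\cC_d^{\mathrm{cut}}$ is the fiber product over $\cC^\partial_{d-1}$ of two restrictions to a face, which gives the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cobcat}]
The second sequence has the section $S\mapsto S\times[-1,1]$. So $\pi_*|\cC_d^{\mathrm{cut}}|$ is generated by the images of the fiber and of the section. Consider the four functors to $\cC_d^\partial$ which take the whole manifold, the first piece, the second piece, and the hypersurface times $I$. Denote the induced homomorphisms by $q,q_1,q_2,q_0$. On the fiber, $q=q_1+q_2$ and $q_0=0$. On the section, all four agree. Hence $q=q_1+q_2-q_0$.

For a $4$-manifold $A$, let $v(A)\colon\pi_*|\cC_d^\partial|\to\pi_*|\cC_{d+4}^\partial|$ be induced by the product with $A$. By the relation just proved, Lemma~\ref{valuation} applies, so $v(\Pi)=0$. The product with $\Pi$ is a map between fiber sequences of the first kind. Therefore the connecting maps $\pi_k|\cC_d|\to\pi_{k-1}|\cC_{d+1}|$ become isomorphisms after inverting $\Pi$. Iterating, we arrive at $\pi_0|\cC_{d+k}|=\Of_{d+k-1}(B)$, and Theorem~\ref{main} completes the proof.
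\end{proof}

\end{document}
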